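# Partial sums of the zeta function are #P-hard at every height

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the computational complexity of the partial sums of $\sum n^{-1/2-it}$ in the Riemann–Siegel range. Given a graph and *any* sufficiently large $t$, we locate in deterministic polynomial time a block of this series whose absolute value reveals the number of perfect matchings of the graph. Consequently the partial sums and the Hurwitz zeta function are #P-hard to evaluate along every efficiently computable, exponentially growing sequence of heights, and the partial sums are also hard on average over the height. The method also shows that $\sum_{n\le N}e(n^c)$ is #P-complete for every non-integral rational $c>2$.

## 1. Introduction: zeta sums and Weyl sums

The objects studied here are the sums

$$S(t,N)=\sum_{n=1}^{N}n^{-1/2-it},\qquad N\le\sqrt{\tau},\qquad \tau=\frac{t}{2\pi},\tag{1.1}$$

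which we call *zeta sums*. For $N=\lfloor\sqrt\tau\rfloor$ this is the main sum of the Riemann–Siegel formula. In general $S(t,N)=\zeta(\tfrac12+it)-\zeta(\tfrac12+it,N+1)$, where the last term is the Hurwitz zeta function. Closely related are the *Weyl sums*

$$\sum_{m=1}^{K}e(P(m)),\qquad e(x)=e^{2\pi ix},\tag{1.2}$$

with $P$ a real polynomial. The main sum splits into $t^{1/(d+1)+o(1)}$ blocks, and on each block the phase is essentially a polynomial of degree $d$.

This subdivision underlies the fast algorithms for (1.1). Hiary [H1] showed that quadratic Weyl sums can be computed in time polynomial in $\log K$, by iterating the transformation law of the truncated theta function (see also [K]). This gives running time $t^{1/3+o(1)}$ for the main sum, an exponent also obtained by Heath-Brown. By tabulating cubic sums with a small cubic coefficient, Hiary [H2] reached $t^{4/13+o(1)}$. Transformation formulas for cubic sums are developed in [H3], approximate evaluation at practical heights in [LB], and quantum algorithms in [Ty]. All these running times are exponential in the length $\log t$ of the input.

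Hardness is known for other kinds of sums. Cai, Chen, Lipton and Lu [CCLL] proved that complete exponential sums in many variables are tractable in degree two and #P-hard in degree three. In one variable, Manders and Adleman [MA] proved that finding a small solution of a quadratic congruence is NP-hard. In both results the coefficients are chosen freely to encode a given instance. We know of no earlier hardness result for (1.1), which has only one real parameter.

Two questions therefore arise. (i) Can $S(t,N)$ be computed in time polynomial in $\log t$? (ii) If not, is the difficulty confined to specially constructed values of $t$? Unless $\mathrm{P}=\mathrm{P}^{\#\mathrm P}$, the answer to (i) is no, and our main theorem shows that the obstruction is present at every large height.

For a graph $G$, let $|G|$ be the total number of its vertices and edges, and let $\mathrm{pm}(G)$ be the number of its perfect matchings. Computing $\mathrm{pm}(G)$ is #P-complete [V].

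**Theorem 1.** *Fix rational numbers $0<\theta_1<\theta_2\le\frac12$. There are a constant $C$ and a deterministic polynomial time algorithm with the following property. Given a graph $G$ and any rational $t\ge\exp(|G|^C)$, it returns integers $N_1<N_2$ in $[\tau^{\theta_1},\tau^{\theta_2}]$ and a rational number $B\ge10\,t^{-1/4}$ such that*

$$\left|\,\frac{|S(t,N_2)-S(t,N_1)|}{B}-\mathrm{pm}(G)\right|\le\frac14 .$$

*The same holds with $[\tau^{\theta_1},\tau^{\theta_2}]$ replaced by $[\sqrt\tau-\tau^{1/3},\sqrt\tau\,]$.*

The theorem is unconditional, and the height $t$ is given to the algorithm rather than chosen by it. In the next statement the permitted error $t^{-1/4}$ is comparable to the last term of the main sum.

**Corollary 2.** *(a) Let $t_j\ge2^j$ be any sequence of rational numbers computable in time polynomial in $j$. Given $j$ in unary and $N\le\sqrt{t_j/2\pi}$, it is #P-complete to compute $S(t_j,N)$ to within $t_j^{-1/4}$. It is #P-hard to compute $\zeta(\frac12+it_j,N+1)$ to the same accuracy.*

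*(b) Suppose that, for every large $j$ and at least two thirds of the integers $t\in[2^j,2^{j+1})$, a fixed polynomial time algorithm computes $S(t,N)$ to within $t^{-1/4}$ for all $N\le\sqrt\tau$. Then $\mathrm P^{\#\mathrm P}\subseteq\mathrm{BPP}$.*

Since we never adjust $t$, the method applies even to sums having no parameter other than their length.

**Theorem 3.** *Fix a non-integral rational number $c>2$. Given $N$, it is #P-complete to compute $\sum_{n\le N}e(n^c)$ to within $1$.*

The proof has two parts. In Section 2 we encode $\mathrm{pm}(G)$ in a Weyl sum of large degree and then lower the degree to three. This is possible because Poisson summation turns a cubic phase into the phase $\nu^{3/2}$, as in Bombieri and Iwaniec [BI], and all Taylor coefficients of $\nu^{3/2}$ are nonzero. In Section 3 we show how to locate a prescribed cubic sum inside a phase over which we have no control. Section 4 contains the applications.

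**Conventions.** Integers and rational numbers are written in binary. Hardness and completeness refer to deterministic polynomial time Turing reductions. We write $\|x\|$ for the distance from $x$ to $\mathbb Z$. Adding an isolated edge to $G$ does not change $\mathrm{pm}(G)$, so we may assume that $|G|$ exceeds any fixed constant and that $G$ has an edge.

## 2. Hardness of cubic Weyl sums

In this section all implied constants are absolute. Our goal is the following reduction.

**Theorem 4.** *Given $G$, one can compute in polynomial time a rational number $\alpha>0$, positive integers $L_1<L_2$, an integer $D\ge2^{|G|}$, and a number $A\ge1$ with $A^2$ rational, such that*

$$U:=\sum_{L_1<m\le L_2}e(\alpha m^3)\qquad\text{satisfies}\qquad|U|=A\bigl(D\,\mathrm{pm}(G)+O(1)\bigr).$$

We begin with a periodic sum. Let $G$ have vertices $0,\dots,v-1$ and $r$ edges. If the $i$-th edge joins $u$ and $u'$, put $a_i=(r+1)^u+(r+1)^{u'}$, and let $T=\sum_{u<v}(r+1)^u$. No carries occur when some of the $a_i$ are added in base $r+1$. Hence the subsets of edges with $\sum a_i=T$ are exactly the perfect matchings.

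Let $p_1,\dots,p_r$ be the first $r$ primes, and define

$$Q=p_1\cdots p_r,\qquad D=1+2^{|G|}r(T+1)Q,\qquad H=QD,$$

$$w_i(m)=\begin{cases}0&m\equiv0\pmod{p_i},\\ a_i&m\equiv1\pmod{p_i},\\ T+1&\text{otherwise,}\end{cases}\qquad w(m)=\sum_{i=1}^rw_i(m)-T.$$

**Lemma 5.** *We have $\sum_{m=1}^He\bigl(m\,w(m)/D\bigr)=D\,\mathrm{pm}(G)$.*

*Proof.* The function $w$ has period $Q$. It vanishes exactly when $m\equiv0$ or $1$ modulo every $p_i$ and the set of $i$ with $m\equiv1\pmod{p_i}$ is a perfect matching. So $w$ has $\mathrm{pm}(G)$ zeros modulo $Q$.

Since $\gcd(Q,D)=1$, the residues of $m$ modulo $Q$ and modulo $D$ vary independently. Fix the first and sum over the second. As $|w(m)|<D$, the result is $D$ if $w(m)=0$ and is $0$ otherwise. $\square$

Next we replace this phase by a polynomial. We use modulus-amplifying polynomials, a device due to Toda [To].

**Proposition 6.** *One can compute in polynomial time a polynomial $R\in\mathbb Q[x]$ with $R(0)=0$ and*

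$$\sum_{m=1}^He(R(m))=D\,\mathrm{pm}(G)+O(1).$$

*Proof.* Let $\ell$ be least with $2^\ell\ge rH^2$, and put $E(x)=1-(1-x^\ell)^\ell$. Let $p$ be prime. If $x\equiv0\pmod p$ then $E(x)\equiv0\pmod{p^\ell}$, and if $x\equiv1\pmod p$ then $E(x)\equiv1\pmod{p^\ell}$. By Fermat's theorem, the polynomial

$$E_{p,u}(m)=E\bigl(1-(m-u)^{p-1}\bigr)$$

is therefore congruent modulo $p^\ell$ to the indicator function of $m\equiv u\pmod p$.

Choose integers $c_{i,u}$ with $|w_i(u)/D-c_{i,u}p_i^{-\ell}|\le p_i^{-\ell}$, and set

$$R(x)=x\Bigl(-\frac TD+\sum_{i=1}^r\sum_{u=0}^{p_i-1}\frac{c_{i,u}}{p_i^\ell}E_{p_i,u}(x)\Bigr).$$

For $1\le m\le H$ we have $\|R(m)-m\,w(m)/D\|\le rH2^{-\ell}\le1/H$, so Lemma 5 gives the formula. The degree of $R$ is at most $\ell^2p_r+1$. This degree and the bit lengths of the coefficients are polynomial in $|G|$. $\square$

To lower the degree we need the van der Corput transformation. Suppose that $g''$ does not vanish on $[a,a']$. For $\nu$ in the range of $g'$, define $x_\nu$ by $g'(x_\nu)=\nu$, and put

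$$g^*(\nu)=g(x_\nu)-\nu x_\nu.$$

Suppose further that $g\in C^3[a,a']$, that $\lambda\le|g''|\le2\lambda$ and $|g'''|\le\lambda_3$, and that $g'$ has range $[\nu_1,\nu_2]$. Theorem 4.9 of [Ti] states that

$$\begin{aligned}\sum_{a<n\le a'}e(g(n))={}&e(\pm\tfrac18)\sum_{\nu_1<\nu\le\nu_2}\frac{e(g^*(\nu))}{|g''(x_\nu)|^{1/2}}\\&+O\Bigl(\lambda^{-1/2}+\log\bigl(2+(a'-a)\lambda\bigr)+(a'-a)(\lambda\lambda_3)^{1/5}\Bigr),\end{aligned}\tag{2.1}$$

where $\pm$ is the sign of $g''$. The case $g''<0$ is the one stated there. The other follows by conjugation, the end terms being absorbed in $O(\lambda^{-1/2})$. We use (2.1) only when the dual sum is very short.

**Proposition 7.** *Let $g\in C^3[a,a']$ and $\lambda=\min|g''|>0$. Suppose that $g'$ has range $[\nu_1,\nu_1+K]$, with integers $\nu_1$ and $K\ge1$, and that*

$$\lambda\le K^{-1},\qquad|g'''|\le\lambda^2K^{-5}.$$

*Then*

$$\Bigl|\sum_{a<n\le a'}e(g(n))\Bigr|=\lambda^{-1/2}\Bigl(\Bigl|\sum_{m=1}^Ke\bigl(g^*(\nu_1+m)\bigr)\Bigr|+O(1)\Bigr).$$

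*Proof.* We have $a'-a\le K/\lambda$, so $\lambda\le|g''|\le\lambda(1+K^{-4})$. Replacing every $|g''(x_\nu)|$ in (2.1) by $\lambda$ thus costs $O(\lambda^{-1/2})$. The logarithm is $O(K^{1/2})=O(\lambda^{-1/2})$. The last error term is at most $(K/\lambda)(\lambda^3K^{-5})^{1/5}=\lambda^{-2/5}\le\lambda^{-1/2}$. $\square$

The next lemma lets one parameter control many Taylor coefficients at once.

**Lemma 8.** *Let $b\ge2$, and let $\kappa_1,\dots,\kappa_\Delta$ be nonzero rational numbers with $|\kappa_{j+1}|\le|\kappa_j|/b$. Given rational $\rho_1,\dots,\rho_\Delta$, one can compute in polynomial time a rational $Y$ with*

$$1\le Y|\kappa_\Delta|\le3,\qquad\|Y\kappa_j-\rho_j\|\le2/b\quad(1\le j\le\Delta).$$

*Proof.* Start with $Y_{\Delta+1}=1/|\kappa_\Delta|$. For $j=\Delta,\dots,1$, choose $Y_j\in[Y_{j+1},Y_{j+1}+1/|\kappa_j|)$ with $Y_j\kappa_j-\rho_j\in\mathbb Z$. Put $Y=Y_1$. Then

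$$|(Y-Y_j)\kappa_j|\le\sum_{i<j}|\kappa_j/\kappa_i|\le2/b,\qquad0\le Y-Y_{\Delta+1}\le2/|\kappa_\Delta|.$$

Each $Y_j$ has the form $(\rho_j+\text{integer})/\kappa_j$, so it has polynomial bit length. $\square$

*Proof of Theorem 4.* Write $R(x)=\sum_{j=1}^\Delta\rho_jx^j$, where $\Delta=\max(3,\deg R)$. Let $b=(\Delta H)^{2\Delta+4}$, which is a perfect square. For $0\le m\le H$ we expand

$$-\tfrac23(b+m)^{3/2}=\sum_{j\ge0}\kappa_jm^j,\qquad\kappa_j=-\tfrac23\binom{3/2}{j}b^{3/2-j}.$$

The $\kappa_j$ are nonzero rational numbers, with $|\kappa_1|=\sqrt b$ and $|\kappa_{j+1}|\le|\kappa_j|/b$ for $j\ge1$. Take $Y$ from Lemma 8. It has bit length polynomial in $|G|$, and $Y\ge b^{\Delta-3/2}\ge b^{3/2}$.

For $1\le m\le H$, we treat the terms with $j\le\Delta$ and those with $j>\Delta$ separately to obtain

$$\Bigl\|-\tfrac23Y(b+m)^{3/2}-Y\kappa_0-R(m)\Bigr\|\le\frac{2\Delta H^\Delta}{b}+\frac{6H^{\Delta+1}}{b}\le\frac1H.$$

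By Proposition 6,

$$\Bigl|\sum_{m=1}^He\bigl(-\tfrac23Y(b+m)^{3/2}\bigr)\Bigr|=D\,\mathrm{pm}(G)+O(1).\tag{2.2}$$

Now put $\alpha=1/(3Y^2)$ and $g(x)=\alpha x^3$ on $[a,a']=[Y\sqrt b,\,Y\sqrt{b+H}]$. The range of $g'$ is $[b,b+H]$, and $g^*(\nu)=-\frac23Y\nu^{3/2}$. Moreover

$$\lambda=\frac{2\sqrt b}{Y}\le\frac2b\le\frac1H,\qquad g'''=\frac{\lambda^2}{2b}\le\lambda^2H^{-5}.$$

So Proposition 7 applies with $K=H$. Together with (2.2) it gives the theorem, with $L_1=\lfloor a\rfloor$, $L_2=\lfloor a'\rfloor$ and $A=\lambda^{-1/2}$. $\square$

**Remark 9.** The sum $U$ has length $K=L_2-L_1\le YH/\sqrt b$, so $\alpha<K^{-2}$. Cubic coefficients of size $K^{-2}$ are those which arise when the main sum is cut into $t^{1/4+o(1)}$ blocks. A polynomial time algorithm for such cubic sums would give running time $t^{1/4+o(1)}$ for the zeta function. Theorem 4 shows that it would also compute $\mathrm{pm}(G)$ in polynomial time.

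## 3. Locating a cubic sum inside a given phase

Fix the output of Theorem 4. Let $q$ be the denominator of $\alpha$, and put $W=q+L_2$. Then

$$W\le\exp(|G|^{C_1})\tag{3.1}$$

for an absolute constant $C_1$. We assume, as we may, that $W$ is large.

We now look for $U$ inside $\sum e(f(n))$, where $f$ is given. We assume that the finitely many derivatives of $f$ which occur, and the real parameters in the statements below, can be computed to $\ell$ binary places in time polynomial in $\ell$ and the input length. This is true for $f(x)=\tau\log x$ and for $f(x)=x^c$. Implied constants may depend on the fixed integer $d$ and on the constants in the hypotheses.

### 3.1 Phases with a small derivative of order at least four

The fact that a slowly varying phase imitates polynomials modulo one is familiar from the study of Hardy field sequences; see for instance [FW]. We need a version that finds the imitation quickly.

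**Lemma 10.** *Fix $d\ge1$ and $c_0\ge2$. Let $\eta>0$ be sufficiently small, and suppose that $f\in C^{d+1}(I)$ satisfies*

$$\eta\le|f^{(d+1)}|\le c_0\eta,\qquad|I|\ge(d!+2)/\eta.\tag{3.2}$$

*Put $\varepsilon=\eta^{1/(2\cdot3^d)}$. Given $P\in\mathbb Q[x]$ of degree at most $d$, one can find in polynomial time a polynomial $\Pi\in\mathbb Z[x]$ and an interval $J\subset I$ of length at least $1/\varepsilon$ such that*

$$|(f-P-\Pi)'|\le2\varepsilon^2\quad\text{on }J.$$

*Proof.* Put $\eta_{d+1}=\eta$ and $\eta_j=\eta_{j+1}^{1/3}$, so that $\eta_1=\varepsilon^2$. Start with $F_{d+1}=f-P$ and $I_{d+1}=I$. For $j=d,\dots,1$ we construct an integer $k_j$ and an interval $I_j\subset I_{j+1}$ such that $F_j=F_{j+1}-k_jx^j$ satisfies

$$\eta_j\le|F_j^{(j)}|\le c_0\eta_j\ \text{ on }I_j,\qquad|I_j|\ge(d!+2)/\eta_j.\tag{3.3}$$

For the index $d+1$ this is (3.2).

Suppose that (3.3) holds for $j+1$. Then $F_{j+1}^{(j)}$ is monotone on $I_{j+1}$, and its range has length at least $d!+2$. From approximate values at the endpoints we find an integer $k_j$ such that this range contains $[j!\,k_j,\;j!\,k_j+1]$. Thus $F_j^{(j)}$ takes every value in $[0,1]$ on $I_{j+1}$.

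By bisection we find a rational point $x_j\in I_{j+1}$ with

$$1.4\,\eta_j\le F_j^{(j)}(x_j)\le1.6\,\eta_j.$$

Let $I_j$ be centred at $x_j$, with rational radius between $0.2/(c_0\eta_j^2)$ and $0.4/(c_0\eta_j^2)$. On $I_{j+1}$ we have $|F_j^{(j+1)}|\le c_0\eta_j^3$, so $\eta_j\le F_j^{(j)}\le2\eta_j$ on $I_j\cap I_{j+1}$. The values $0$ and $1$ are attained in $I_{j+1}$ on opposite sides of $x_j$, and therefore $I_j\subset I_{j+1}$. For small $\eta$ the length of $I_j$ is at least $(d!+2)/\eta_j$. This proves (3.3).

Finally take $\Pi=\sum_jk_jx^j$ and $J=I_1$. There are $d$ bisections, each with polynomially many steps and polynomial precision. $\square$

**Proposition 11.** *In the setting of Lemma 10, suppose that $d\ge3$ and $\varepsilon\le1/W$. Then one can find in polynomial time integers $N_1<N_2$ in $I$, with $N_2-N_1\le W$, such that*

$$\Bigl|\sum_{N_1<n\le N_2}e(f(n))\Bigr|=|U|+O(1).$$

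*Proof.* Apply Lemma 10 with $P(x)=\alpha x^3$, and write $F=f-P-\Pi$. The interval $J$ has length at least $q+L_2$, so it contains an interval $[n_0,n_0+L_2]$ with $n_0$ a multiple of $q$. For integers $0\le m\le L_2$ we have $\alpha(n_0+m)^3\equiv\alpha m^3\pmod1$ and $|F(n_0+m)-F(n_0)|\le2\varepsilon^2W\le2/W$. Hence

$$e(f(n_0+m))=e(F(n_0))\,e(\alpha m^3)+O(1/W).$$

Sum over $L_1<m\le L_2$, and take $N_i=n_0+L_i$. $\square$

### 3.2 Phases with a small third derivative

Proposition 11 needs a large third derivative, so it does not reach the range $n>t^{1/3}$ of the zeta sum. There we work near a point at which $f''$ is an integer, and look for $U$ in the dual sum.

**Proposition 12.** *Let $V\ge W^{300}$, and let $f$ be of class $C^4$ on $I=[x_*-3V^{5/4},\,x_*]$. Suppose that $f''(x_*)=k\in\mathbb Z$ and that*

$$|f'''|\asymp V^{-2},\qquad|f^{(4)}|\ll V^{-4}\qquad\text{on }I.$$

*Then one can find in polynomial time integers $N_1<N_2$ in $I$, with $N_2-N_1\ll WV^{3/4}$, and a number $A'\ge1$, computable to any precision in polynomial time, such that*

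$$\Bigl|\sum_{N_1<n\le N_2}e(f(n))\Bigr|=A'\bigl(|U|+O(1)\bigr).$$

*Proof.* Put $g(x)=f(x)-k(x^2-x)/2$. Then $e(g(n))=e(f(n))$ for integers $n$, and $g''(x_*)=0$. Since $g'''=f'''$ has constant sign,

$$|g''|\asymp V^{-3/4}\qquad\text{on }I'=[x_*-2V^{5/4},\,x_*-V^{5/4}].$$

Hence $g'$ maps $I'$ bijectively onto an interval $I^*$ of length $\asymp V^{1/2}$.

On $I^*$ we have $(g^*)'(\nu)=-x_\nu$ and $dx_\nu/d\nu=1/g''(x_\nu)$. Differentiating, with the right-hand sides evaluated at $x_\nu$, gives

$$(g^*)''=-\frac1{g''},\qquad(g^*)'''=\frac{g'''}{(g'')^3},\qquad(g^*)^{(4)}=\frac{g^{(4)}}{(g'')^4}-\frac{3(g''')^2}{(g'')^5}.$$

In the last expression the first term is $O(V^{-1})$, and the second has absolute value $\asymp V^{-1/4}$. So $g^*$ satisfies (3.2) on $I^*$, with $d=3$ and $\eta\asymp V^{-1/4}$. The corresponding $\varepsilon\asymp V^{-1/216}$ is at most $1/W$. The first three derivatives of $g^*$ are computable in polynomial time, because $x_\nu$ can be found by bisection.

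Proposition 11 therefore gives integers $\nu_1$ and $1\le K\le W$, with $[\nu_1,\nu_1+K]\subset I^*$, such that

$$\Bigl|\sum_{m=1}^Ke\bigl(g^*(\nu_1+m)\bigr)\Bigr|=|U|+O(1).$$

Let $[a,a']\subset I'$ be the preimage of $[\nu_1,\nu_1+K]$ under $g'$. Its length is $\asymp KV^{3/4}$. Let $\lambda\asymp V^{-3/4}$ be the minimum of $|g''|$ on it; this is attained at an endpoint. Since $V\ge W^{300}$, we have $\lambda\le K^{-1}$ and $|g'''|\le\lambda^2K^{-5}$.

Now apply Proposition 7, and put $A'=\lambda^{-1/2}$. Take for $N_1,N_2$ integers within distance $1$ of $a,a'$. This rounding changes the sum by $O(1)$. $\square$

## 4. Hardness at every height

### 4.1 Zeta sums

*Proof of Theorem 1.* Let $f(x)=\tau\log x$, so that $n^{-it}$ is the complex conjugate of $e(f(n))$. Fix a rational $\theta\in(\theta_1,\theta_2)$ with $1/\theta\notin\mathbb Z$, and put $d=\lfloor1/\theta\rfloor\ge2$. By (3.1), taking $C$ large ensures that any fixed positive power of $t$ exceeds any fixed power of $W$. We use this without further comment.

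*Case $d\ge3$.* Choose an integer $M\asymp\tau^\theta$, and let $I=[M,2M]$. On $I$ we have

$$|f^{(d+1)}|\asymp\tau^{1-(d+1)\theta},\qquad|I|\,\tau^{1-(d+1)\theta}\asymp\tau^{1-d\theta}.$$

The first exponent is negative and the second is positive. So (3.2) holds with $\eta\asymp\tau^{1-(d+1)\theta}$, and Proposition 11 applies. Put $A'=1$. The resulting block satisfies $(N_2-N_1)^2\le W^2\le N_1$.

*Case $d=2$.* Here $\frac13<\theta<\frac12$. Choose a positive integer $k\asymp\tau^{1-2\theta}$, and put

$$x_*=\sqrt{\tau/k}\asymp\tau^\theta,\qquad V=\sqrt{x_*/k}\asymp\tau^{(3\theta-1)/2}.$$

Then $f''(x_*)=-k$ and $V^2\le x_*$. In particular $3V^{5/4}\le x_*/2$. On $[x_*/2,x_*]$ we have

$$|f'''|\asymp\frac{\tau}{x_*^3}=V^{-2},\qquad|f^{(4)}|\asymp\frac{V^{-2}}{x_*}\le V^{-4}.$$

So Proposition 12 applies. The resulting block satisfies $(N_2-N_1)^2\ll W^2V^{3/2}\ll N_1$.

In both cases $N_1,N_2\asymp\tau^\theta$, so they lie in $[\tau^{\theta_1},\tau^{\theta_2}]$. For the last assertion of the theorem we repeat the second case with $k=1$. Then $x_*=\sqrt\tau$ and $V=\tau^{1/4}$, so $N_1$ and $N_2$ lie within $3\tau^{5/16}\le\tau^{1/3}$ of $\sqrt\tau$, and below it.

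It remains to insert the weight $n^{-1/2}$. In every case

$$\sum_{N_1<n\le N_2}\bigl|n^{-1/2}-N_1^{-1/2}\bigr|\le N_1^{-3/2}(N_2-N_1)^2\ll N_1^{-1/2}.$$

Since $A,A'\ge1$, Theorem 4 gives

$$|S(t,N_2)-S(t,N_1)|=B_0\bigl(\mathrm{pm}(G)+O(1/D)\bigr),\qquad B_0=N_1^{-1/2}A'AD.$$

Here $B_0\ge Dt^{-1/4}$ and $D\ge2^{|G|}$. Let $B$ be a rational approximation to $B_0$ with relative error at most $2^{-|G|}/100$. As $\mathrm{pm}(G)\le2^{|G|}$ and $|G|$ is large, $B$ has the required properties. $\square$

*Proof of Corollary 2.* (a) Given $G$, take $j=\lceil2|G|^C\rceil$ and apply Theorem 1 with $t=t_j$. Errors of size $t^{-1/4}$ in the two sums change $|S(t,N_2)-S(t,N_1)|/B$ by at most $1/5$. Since $\frac14+\frac15<\frac12$, rounding recovers $\mathrm{pm}(G)$. The same argument applies to the Hurwitz zeta function, because

$$S(t,N_2)-S(t,N_1)=\zeta(\tfrac12+it,N_1+1)-\zeta(\tfrac12+it,N_2+1).$$

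Conversely, each term of $S(t,N)$ can be computed in polynomial time to within $t^{-1}/N$. After scaling and adding a constant, the approximate real and imaginary parts are nonnegative integers. The sum over $n\le N$ of such a polynomial time computable function is a #P function.

(b) With $j$ as above, choose a random integer $t\in[2^j,2^{j+1})$ and run the same reduction. It returns $\mathrm{pm}(G)$ with probability at least $2/3$. Repeating and taking the majority answer makes the error probability exponentially small. $\square$

### 4.2 Sums of powers

*Proof of Theorem 3.* Let $f(x)=x^c$ and $d=\lfloor c\rfloor$. Put $M=2^{|G|^C}$, where the integer $C$ is large in terms of $c$.

If $d\ge3$, then $|f^{(d+1)}|\asymp M^{c-d-1}$ on $[M,2M]$. Since $-1<c-d-1<0$, Proposition 11 applies.

If $d=2$, the range of $f''$ on $[M,2M]$ has length $\asymp M^{c-2}$. So we can find $x_*\in[M,2M]$ with $f''(x_*)\in\mathbb Z$. Put $V=M^{(3-c)/2}$, and note that $V^2\le M$. On $[x_*/2,x_*]$ we have $|f'''|\asymp V^{-2}$ and $|f^{(4)}|\asymp V^{-2}/M\le V^{-4}$, so Proposition 12 applies.

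In either case we obtain $N_1<N_2$ and $A'\ge1$ with

$$\Bigl|\sum_{N_1<n\le N_2}e(n^c)\Bigr|=A'A\bigl(D\,\mathrm{pm}(G)+O(1)\bigr).$$

The sums up to $N_1$ and up to $N_2$, each known to within $1$, thus determine $\mathrm{pm}(G)$. The converse reduction is the same as in Corollary 2. $\square$

**Remark 13.** For positive integers $c$ the sum in Theorem 3 equals $N$. Hence, unless $\mathrm P=\mathrm P^{\#\mathrm P}$, the rational exponents $c\ge2$ for which it can be computed in polynomial time are exactly the integers.

**Remark 14.** The reduction uses two cutoffs to isolate one block. It does not prove that the complete main sum, or $\zeta(\frac12+it)$ itself, is hard to compute, and that question remains open. It does show that, unless $\mathrm P=\mathrm P^{\#\mathrm P}$, no polynomial time method for $\zeta(\frac12+it)$ can also deliver the partial sums, as the subdivision methods do. This is so even for partial sums that omit at most $\tau^{1/3}$ terms of the main sum.
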